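\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\begin{document}

\title{\texttt{CLASSIFICATION OF THE QUANTUM LIMITS OF THE CAT MAP}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify, up to isogeny, the semiclassical measures of a quantized hyperbolic automorphism of the two-dimensional torus. They are the invariant measures whose ergodic components can be matched in \emph{Fourier dual pairs}. Along one explicit sequence of Planck constants the description is exact. We also prove a \emph{zero--half law}: along any sequence of Planck constants, the infimum of the weights of the Lebesgue component is either $0$ or at least $\frac12$. We determine the sequences for which it is $0$.
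\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\subsection{Hannay--Berry model}
Let $A\in \mathrm{SL}_2(\Z)$ be hyperbolic, with eigenvalues $\lambda^{\pm1}$, $|\lambda|>1$, acting on $\T=\R^2/\Z^2$. For each Planck constant $1/N$, the model of Hannay and Berry \cite{HB} attaches to $A$ a unitary operator $U$ on a space of dimension $N$. As $N\to\infty$, the phase space distributions of eigenvectors of $U$ accumulate on $A$-invariant probability measures. These are the \emph{semiclassical measures}, or \emph{quantum limits}, of $A$.

\subsection{Equidistribution}
Most eigenvectors converge to the Lebesgue measure $\Leb$ \cite{BD}. All of them do if $N$ is confined to a suitable set of density one \cite{KR2,Bou}. So do all Hecke eigenvectors \cite{KR1}, and for these Gurevich and Hadani \cite{GH} proved the conjectured rate $N^{-1/2}$ for prime $N$. These theorems give conditions under which the limit is $\Leb$. The question which motivates \cite{GH} is broader: what can the eigenvectors of $U$ do in the semiclassical limit?

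\subsection{The classification problem}
Faure, Nonnenmacher and De Bi\`evre \cite{FND} showed that $\frac12(\Leb+\delta_0)$ is a quantum limit. The same holds for $\frac12(\Leb+\nu)$, for every invariant $\nu$ \cite{FN}. In the other direction, a quantum limit satisfies several constraints. Its atomic part weighs no more than its Lebesgue part \cite{FN}, which improves on \cite{BoD2}. Its ergodic components of low entropy are balanced by components of high entropy \cite{Br}; see also \cite{Ri}. Its support is the whole torus \cite{Sc}.

Faure and Nonnenmacher posed the problem of identifying the set of all quantum limits \cite[\S1 and \S5.1]{FN}. Elliptic and parabolic maps are treated in \cite{FD}, and \cite{No} is a recent survey. For hyperbolic maps, as far as we know, the literature contains no condition which is both necessary and sufficient.

\subsection{Fourier duality}
Let $\psi\in L^2(\R)$ be a unit vector. Wrap the density $|\psi|^2$ around $\T$ along the unstable line of $A$. Wrap the density $|\widehat\psi|^2$ of its Fourier transform, suitably scaled, along the stable line. We call two invariant measures \emph{dual} if they are simultaneous weak limits of these two distributions. This is an uncertainty principle on the real line. It involves no Planck constant $1/N$, no propagator and no eigenvalue equation.

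\subsection{Results}
\begin{enumerate}
\item \textbf{Classification} (Theorem \ref{A}). The average of two dual measures is a quantum limit. Conversely, every quantum limit is dual to an isogenous copy of itself, that is, to its image under a finite-to-finite algebraic correspondence commuting with $A$. Thus, up to isogeny, the quantum limits are the measures whose ergodic components can be matched in dual pairs.
\item \textbf{A classical criterion} (Corollary \ref{B}). An ergodic measure other than $\Leb$ has positive weight in some quantum limit without Lebesgue component if and only if it is not singular to one of its nontrivial homoclinic translates.
\item \textbf{Zero--half law} (Theorem \ref{C}). Along a sequence of integers $N$, either every quantum limit dominates $\frac12\Leb$, or the Lebesgue weight can be arbitrarily small. The second case occurs exactly when, infinitely often, a bounded multiple of $1/N$ is a sum of boundedly many fractions $\pm\lambda^a/(\lambda^P-1)$.
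\end{enumerate}

\subsection{The approach}
Observables at times $0$ and $n$ commute up to a phase, governed by the point $A^n/N$ of an auxiliary torus. The expectation of their commutator is a Fourier--Stieltjes transform in $n$, and it vanishes up to the Ehrenfest time. Transforms which vanish on one side are very rigid. We exploit this through Rajchman's theorem, and through an argument modelled on the work of Helson, Cohen and It\^o--Amemiya on idempotent measures \cite{He,Co,IA}. To construct eigenvectors we concatenate independent copies of a given state. A Gaussian factor, as in \cite{HR}, and the specification property remove the resulting errors.

Several other ideas are borrowed. The comparison of time $0$ with the Ehrenfest time comes from \cite{BoD2,FN}, and the use of short periods from \cite{BoD1,FND}. The role of the commutator phases, and of quadratic irrational deformation parameters, was recognized for the noncommutative cat map in \cite{BNS,NT}. Lemma \ref{rec} is close to a theorem of B\'ezivin \cite{Be}.

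\subsection{Remarks}
\textbf{Remark 1: The role of isogeny.} Isogenies preserve the Lebesgue weight and the entropies of the ergodic components, but they change Fourier coefficients. We determine which isogeny classes contain a quantum limit, and exactly which measures occur along one sequence $N_M$. We do not determine all the members of a class which occur along other sequences. Corollary \ref{B} and Theorem \ref{C} carry no such ambiguity.

\medskip\noindent
\textbf{Remark 2: Long periods.} The exceptional integers in Theorem \ref{C} need not have a quantum period of order $\log N$. Put $u_M=(\lambda^M-\lambda^{-M})/(\lambda-\lambda^{-1})$. The identity
\[
\frac1{u_Mu_{M+1}}=\frac{\lambda^M}{u_M}-\frac{\lambda^{M+1}}{u_{M+1}}
\]
shows that $N=|u_Mu_{M+1}|$ is exceptional. For large $M$, the order of $A$ modulo this $N$ is a multiple of $M(M+1)$.

\subsection{Structure of the paper}
\textbf{Part I} (Sections \ref{s1}--\ref{s3}) sets up the classical and quantum systems and states the results. \textbf{Part II} (Section \ref{s4}) proves the classification. \textbf{Part III} (Section \ref{s5}) proves the zero--half law. The Appendix contains the proofs of two technical lemmas.

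\section{Classical Torus}\label{s1}
Let $\Lambda=\Z^2$, $\omega(\xi,\eta)=\xi_1\eta_2-\xi_2\eta_1$ and $e(t)=e^{2\pi it}$. The characters of $\T$ are $e_\xi(x)=e(\omega(\xi,x))$ for $\xi\in\Lambda$, and we put $\widehat\mu(\xi)=\int e_\xi\,d\mu$. Choose eigenvectors $v_\pm$ for $\lambda^{\pm1}$ with $\omega(v_+,v_-)=1$. We write $\xi=\xi^+v_++\xi^-v_-$, and $|\xi|$ is the Euclidean norm in these coordinates.

An \emph{invariant measure} is an $A$-invariant Borel probability measure on $\T$. Since $\Leb$ is ergodic, the absolutely continuous part of an invariant $\mu$ has the form $w(\mu)\Leb$. We call $w(\mu)$ the \emph{Lebesgue weight}. It is also the weight of $\Leb$ in the ergodic decomposition of $\mu$.

The \emph{homoclinic points} are the points $z$ with $A^nz\to0$ as $|n|\to\infty$. They are the images of the vectors $\eta^+v_+$, $\eta\in\Lambda$, and they form a group isomorphic to $\Lambda$.

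\subsection{Isogenies}
Put $K=\Q[A]$, $K_\R=\R[A]$ and $\OO=K\cap M_2(\Z)$. We describe $a\in K_\R$ by its eigenvalues $(a^+,a^-)$ on $v_\pm$, and $\bar a$ is obtained by exchanging them. The map $a\mapsto a^+$ identifies $K$ with $\Q(\lambda)$.

A nonzero $a\in\OO$ is an \emph{isogeny} of $\T$, and $\widehat{a_*\mu}(\eta)=\widehat\mu(\bar a\eta)$. For $k\geq1$, let $k^*\mu$ be the lift of $\mu$ through $x\mapsto kx$ which is invariant under the $k$-torsion translations. Its Fourier coefficient at $k\eta$ is $\widehat\mu(\eta)$, and its other coefficients vanish. We call $k^*a_*\mu$ an \emph{isogenous copy} of $\mu$. It has the same Lebesgue weight as $\mu$.

Two ergodic measures $\alpha,\beta$ are \emph{isogenous} if $a_*\alpha=b_*\beta$ for some isogenies $a,b$. Two invariant measures are isogenous if their ergodic decompositions can be coupled so that the coupled components are almost surely isogenous. If $\mu'$ is an isogenous copy of $\mu$, then both $\mu'$ and $\frac12(\mu+\mu')$ are isogenous to $\mu$.

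\section{Quantization of the Torus}\label{s2}

\subsection{Weyl systems}
Let $\sigma$ be a real alternating form on a lattice $\mathbf L$. A \emph{Weyl system} is a family of unitary operators with
\[
W(v)W(v')=e\big(\tfrac12\sigma(v,v')\big)W(v+v').
\]
A \emph{$\sigma$-state} is a function $\varphi(v)=\langle W(v)\psi,\psi\rangle$ with $\|\psi\|=1$. Equivalently, $\varphi(0)=1$ and the kernel $\varphi(v-v')e(\frac12\sigma(v,v'))$ is positive semidefinite. These are the states of the twisted group algebra $C^*(\mathbf L,\sigma)$. We use four standard facts.

\begin{itemize}
\item[(S1)] The $\sigma$-states form a compact convex set. It does not change if we replace $\sigma$ by $-\sigma$, or add to $\sigma$ a form with values in $2\Z$. If $\sigma_j\to\sigma$, a pointwise limit of $\sigma_j$-states is a $\sigma$-state.
\item[(S2)] The product of a $\sigma$-state and a $\sigma'$-state is a $(\sigma+\sigma')$-state.
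\item[(S3)] A state on a subgroup of $\mathbf L$, extended by zero, is a state on $\mathbf L$.
\item[(S4)] If $|\vartheta(v,v')|\le\epsilon\|v\|\|v'\|$ for a Euclidean norm on $\mathbf L\otimes\R$, then $\exp(-2\epsilon\|v\|^2)$ is a $\vartheta$-state.
\end{itemize}
For (S4), put $\vartheta$ in normal form. On a plane where $\vartheta=h\,\omega$, the vacuum state is $\exp(-\frac\pi2|h|\|v\|^2)$. Now multiply by a classical Gaussian.

\subsection{The quantum system}
A \emph{quantization} with Planck constant $1/N$ is an irreducible Weyl system $\pi$ for $(\Lambda,\omega/N)$, together with a unitary $U$ such that
\[
U\pi(\xi)U^{-1}=\pi(A\xi).
\]
The Hilbert space has dimension $N$. The operators $\pi(N\eta)$ are scalars, and these scalars determine $\pi$. We have $\Tr\pi(\xi)=0$ for $\xi\notin N\Lambda$.

The \emph{standard} quantization has $\pi(N\eta)=1$ for even $N$, and $\pi(N\eta)=(-1)^{\eta_1\eta_2+\eta_1+\eta_2}$ for odd $N$. It exists for all $A$ and $N$. It satisfies
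\begin{equation}\label{std}
\pi(\xi)=1\quad(\xi\in2\Lambda\cap N\Lambda),\qquad \pi(\xi+2N\eta)=\pi(\xi).
\end{equation}
A \emph{semiclassical measure along} $N_j\to\infty$ is a measure $\mu$ such that, along a subsequence, $\langle\pi(\xi)\psi_j,\psi_j\rangle\to\widehat\mu(\xi)$ for all $\xi$. Here $\psi_j$ is a unit eigenvector of $U$ in some quantization with Planck constant $1/N_j$.

\subsection{Dual pairs}
For real $t\neq0$ consider the following form on $\Lambda^2$:
\[
\sigma_t\big((\xi,\eta),(\xi',\eta')\big)=t\,(\eta^+\xi'^--\xi^-\eta'^+).
\]
Put $\mathcal F_t\psi(p)=|t|^{-1/2}\int\psi(q)e(pq/t)\,dq$. The next lemma is proved in the Appendix.

\begin{lemma}\label{schr}
For invariant measures $\mu_0,\mu_1$ the following are equivalent.
\begin{enumerate}
\item There are unit vectors $\psi_n\in L^2(\R)$ such that, for all $f\in C(\T)$,
\[
\int f(qv_+)|\psi_n(q)|^2dq\to\int f\,d\mu_0,\qquad
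\int f(pv_-)|\mathcal F_t\psi_n(p)|^2dp\to\int f\,d\mu_1 .
\]
\item There is a $\sigma_t$-state $\varphi$ with $\varphi(\xi,0)=\widehat\mu_0(\xi)$ and $\varphi(0,\eta)=\widehat\mu_1(\eta)$.
\end{enumerate}
\end{lemma}

\begin{definition}
Such a pair $(\mu_0,\mu_1)$ is \emph{$t$-dual}. It is \emph{dual} if it is $t_*$-dual, where $t_*=2(\lambda-\lambda^{-1})$.
\end{definition}

By (S1), the dual pairs form a compact convex set, and the sign of $t$ is irrelevant. By (S3), the pairs $(\nu,\Leb)$ and $(\Leb,\nu)$ are dual for every invariant $\nu$.

\section{The Quantum Limits}\label{s3}
The integers $u_M$ of Remark 2 are even for infinitely many $M$. For these $M$ put $N_M=|u_M|/2$.

\begin{theorem}[Classification]\label{A}\
\begin{enumerate}
\item The semiclassical measures along $N_M$, in the standard quantization, are exactly the averages $\frac12(\mu_0+\mu_1)$ of dual pairs.
\item Let $\mu$ be a semiclassical measure, for any sequence and any quantizations. Then $(\mu,\mu')$ is dual for some isogenous copy $\mu'$ of $\mu$.
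\item Every dual pair is an integral of dual pairs of ergodic measures.
\end{enumerate}
Consequently, an invariant measure is isogenous to a semiclassical measure if and only if it is isogenous to
\[
\int\tfrac12(\alpha+\beta)\,d\mathbf P(\alpha,\beta)
\]
for some probability $\mathbf P$ on the dual pairs of ergodic measures.
\end{theorem}

Call an ergodic measure \emph{rigid} if it is singular to each of its translates by a nonzero homoclinic point. Periodic orbit measures are rigid. Gibbs measures of H\"older potentials are not.

\begin{corollary}[Homoclinic criterion]\label{B}\
\begin{enumerate}
\item The rigid ergodic components of a semiclassical measure $\mu$ have total weight at most $w(\mu)$.
\item If $\alpha$ is ergodic and not rigid, then $\frac12(\alpha+\beta)$ is semiclassical for some ergodic $\beta\ne\Leb$.
\end{enumerate}
\end{corollary}

\begin{theorem}[Zero--half law]\label{C}
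For a sequence $N_j\to\infty$ the following are equivalent.
\begin{enumerate}
\item[(a)] Some semiclassical measure along $N_j$ has Lebesgue weight less than $\frac12$.
\item[(b)] The standard quantization has semiclassical measures along $N_j$ of arbitrarily small Lebesgue weight.
\item[(c)] There is $k$ such that infinitely many $N=N_j$ satisfy an identity
\begin{equation}\label{comb}
\frac mN=\sum_{i=1}^r\pm\frac{\lambda^{a_i}}{\lambda^{P_i}-1}
\end{equation}
with integers $1\le m,r\le k$, $\ |a_i|\le k\log N$ and $1\le P_i\le k\log N$.
\end{enumerate}
\end{theorem}

For a given $k$, only $O_k((\log X)^{2k})$ integers $N\le X$ satisfy \eqref{comb}.

\section{Proof of the Classification Theorem}\label{s4}

\subsection{Preparation stage}
\begin{lemma}\label{ehr}
Suppose that eigenvectors $\psi_j$ converge to $\mu$, and that $\lambda^{T_j}/N_j\to t\ne0$ for some integers $T_j$. Then $(\mu,\mu)$ is $t$-dual.
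\end{lemma}

\begin{proof}
The function $(\xi,\eta)\mapsto\langle\pi(\xi+A^{T_j}\eta)\psi_j,\psi_j\rangle$ is a state for the pull-back of $\omega/N_j$. These forms tend to $\sigma_t$, because $A^{T_j}/N_j\to(t,0)$. As $\psi_j$ is an eigenvector, the restrictions to both factors tend to $\widehat\mu$. Apply (S1).
\end{proof}

Since $\lambda^M/N_M$ accumulates only at $\pm t_*$, this gives one inclusion in Theorem \ref{A}(1).

\subsection{Construction of eigenvectors}
We prove the other inclusion. Let $\varphi$ be a $\sigma_{t_*}$-state for a dual pair $(\mu_0,\mu_1)$, and put $\mu=\frac12(\mu_0+\mu_1)$. Fix a finite set $\Xi\subset\Lambda$. Implied constants depend only on $A$ and $\Xi$.

Put $N=N_M$ and $\delta=A-A^{-1}$. Then $A^M-A^{-M}=2\varepsilon N\delta$ with $\varepsilon=\pm1$. Hence $A^{2M}\equiv1\pmod{2N}$, and $\pi(A^n\xi)$ has period $2M$ in $n$. Moreover, $A^{M+d}/N=2\varepsilon\delta A^d(1-A^{-2M})^{-1}$. Comparing eigenvalues gives, for $|d|\le M$,
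\begin{equation}\label{est}
\frac{A^d}{N}=O(|\lambda|^{|d|-M}),\qquad
\frac{A^{M+d}}N=
\begin{cases}
O(|\lambda|^{-|d|}),&d<0,\\
(\varepsilon t_*,0)+O(|\lambda|^{-2M}),&d=0,\\
2\varepsilon\delta A^d+O(|\lambda|^{-d}),&d>0.
\end{cases}
\end{equation}

We use two parameters $b\le L$. In this subsection $o(1)$ refers to letting $M\to\infty$, then $L\to\infty$, then $b\to\infty$. Choose a maximal family of intervals
\[
I_i=[c_i-L,c_i+L]\subset[-M+b,-b],\qquad 1\le i\le n,
\]
with centres spaced by $2L+b$. The intervals $I_i$ and $I_i+M$ cover all but a proportion $o(1)$ of the period $[-M,M)$.

\step1 \emph{Independent copies of $\varphi$.} Let $\mathbf L=(\Lambda^2)^n$. For $v=(v_i)$ with $v_i=(\xi_i,\eta_i)$, put
\[
p(v)=\sum_iA^{c_i}(\xi_i+A^M\eta_i),\qquad \|v\|^2=|\lambda|^{-2L}\sum_i\big(|\xi_i|^2+|\eta_i|^2\big).
\]
Let $\sigma$ be the pull-back of $\omega/N$ by $p$. Its $(i,i')$ block involves the matrices \eqref{est} with $d=\pm(c_i-c_{i'})$. Here $|d|\le M-2L-2b$, and $|d|\geq2L+b$ if $i\ne i'$. The matrices $2\delta A^d$ contribute even integers. So Schur's test gives
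\[
\sigma\equiv\bigoplus_i\sigma_{\varepsilon t_*}+\vartheta\pmod{2\Z},\qquad
|\vartheta(v,v')|\le C|\lambda|^{-b}\|v\|\|v'\|.
\]
By (S1), (S2) and (S4), the function
\[
\Phi(v)=\exp\big(-2C|\lambda|^{-b}\|v\|^2\big)\prod_i\varphi(v_i)
\]
is a $\sigma$-state.

For $\xi\in\Xi$, let $\mathcal V(\xi)$ be the family of vectors supported in one block and equal there to $(A^s\xi,0)$ or $(0,A^s\xi)$, where $|s|\le L$. They satisfy $\|v\|\le|\xi|$. Let $Y(\xi)$ be the average of $W(v)$ over $\mathcal V(\xi)$. In the state $\Phi$, operators from different blocks are uncorrelated up to $O(|\lambda|^{-b})$. Therefore $Y(\xi)$ has mean $\widehat\mu(\xi)+O(|\lambda|^{-b})$ and variance $O(|\lambda|^{-b}+1/n)$.

The minimum over all states of a positive element is attained at a pure state. Hence there are an \emph{irreducible} Weyl system $W$ for $\sigma$ and a unit vector $\psi$ with
\begin{equation}\label{var}
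\sum_{\xi\in\Xi}\|(Y(\xi)-\widehat\mu(\xi))\psi\|^2=o(1).
\end{equation}

\step2 \emph{Identifying the representation.} The map $p$ is onto, so $\pi\circ p$ is irreducible. An irreducible Weyl system for $\sigma$ is determined by its scalar values on the finite index subgroup $p^{-1}(N\Lambda)$. Thus we may assume that $W=\chi\cdot(\pi\circ p)$ for a character
\[
\chi(v)=\prod_ie_{\xi_i}(x_i)e_{\eta_i}(y_i),\qquad x_i,y_i\in\T.
\]
Bowen's specification property \cite{Bow} says that finitely many orbit segments, placed in time with gaps at least $b$, are shadowed by one orbit, with an error which tends to $0$ as $b\to\infty$. It provides $x\in\T$ such that
\[
A^{-c_i-s}x=A^{-s}x_i+o(1),\qquad A^{-M-c_i-s}x=A^{-s}y_i+o(1)\qquad(|s|\le L).
\]
All the times involved have absolute value at most $M-b$. So we may round $x$ to $N^{-1}\Lambda$, at a cost $O(|\lambda|^{-b})$.

We now have $\chi(v)=e_{p(v)}(x)+o(1)$ on each $\mathcal V(\xi)$. The system $e_\xi(x)\pi(\xi)$ is conjugate to $\pi(\xi)$ by a Weyl operator. Hence \eqref{var} holds, for another unit vector $\psi$, with $W=\pi\circ p$.

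\step3 \emph{Passing to an eigenvector.} For $W=\pi\circ p$, the operator $Y(\xi)$ differs by $o(1)$ in norm from
\[
\overline\pi(\xi)=\frac1{2M}\sum_{l\bmod 2M}\pi(A^l\xi).
\]
So the positive operator $\sum_{\xi\in\Xi}(\overline\pi(\xi)-\widehat\mu(\xi))^*(\overline\pi(\xi)-\widehat\mu(\xi))$ has least eigenvalue $o(1)$. It commutes with $U$, so that eigenspace contains a unit eigenvector $\psi$ of $U$. For this vector and $\xi\in\Xi$,
\[
\langle\pi(\xi)\psi,\psi\rangle=\langle\overline\pi(\xi)\psi,\psi\rangle=\widehat\mu(\xi)+o(1).
\]
A diagonal argument over $\Xi$ completes the proof of Theorem \ref{A}(1). \qed

\subsection{The commutator function}\label{ultra}
Let $\mu$ be a semiclassical measure with $w(\mu)<\frac12$, the limit of eigenvectors $\psi_j$. Fix a nonprincipal ultrafilter on the indices $j$. We take limits along it and drop $j$ from the notation.

Let $G\supset\Z$ be the ultrapower of $\Z$. It is an ordered abelian group, and it contains the Ehrenfest time $T=\lfloor\log N/\log|\lambda|\rfloor$. The letter $s$ will denote an ordinary integer, and a \emph{coset} is a set $n+\Z$ with $n\in G$.

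The ultraproduct of the Hilbert spaces contains $\Omega=(\psi_j)$. Normalize each $U$ so that it fixes $\psi_j$. Then $R(n)=(U^{n_j})$ is a unitary representation of $G$ which fixes $\Omega$. Let $\Pi$ be the projection on the fixed vectors of $R(1)$.

In the compact torus $\X=K_\R/\OO$, on which $A$ acts hyperbolically, put
\[
x(n)=\lim A^n/N.
\]
Then $x(n+1)=Ax(n)$ and $x(-n)=\overline{x(n)}$. For a pair $\xi,\eta\in\Lambda\setminus\{0\}$ define
\[
\mathsf a(n)=\langle R(n)\pi(\xi)\Omega,\pi(\eta)\Omega\rangle,\qquad
\mathsf b(n)=\langle R(-n)\pi(-\eta)\Omega,\pi(-\xi)\Omega\rangle .
\]
These are the expectations of the products of $\pi(A^n\xi)$ and $\pi(-\eta)$ in the two orders. Hence
\begin{equation}\label{comm}
\mathsf b(n)=\gamma(x(n))\,\mathsf a(n),
\end{equation}
where $\gamma(z)=e(\omega(\eta,z\xi))$ is a character of $\X$.

\begin{lemma}[Correlation Lemma]\label{corr}
There are $c>0$ and a finite set of pairs $(\xi,\eta)$ with the following property. For every $n\in G$, one of these pairs gives a function $s\mapsto\mathsf a(n+s)$ whose Ces\`aro mean has modulus at least $c$.
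\end{lemma}

We say that such a pair is \emph{adapted} to $n$.

\begin{proof}
Choose a Lebesgue null set which carries the singular part of $\mu$. Approximate its indicator in $L^2(\mu+\Leb)$ by a real trigonometric polynomial $f$ with no constant term. Since $1-w(\mu)>\frac12$, we can arrange that
\[
2\Big(\int f\,d\mu\Big)^2>\int f^2d\mu.
\]
Let $\phi=\pi(f)\Omega$, where $\pi$ is extended linearly. Then $\|\phi\|^2=\int f^2d\mu$, and $\Pi\phi=(\int f\,d\mu)\Omega+\phi'$ with $\phi'\perp\Omega$. For every $n$,
\[
\operatorname{Re}\langle\Pi R(n)\phi,\phi\rangle\geq\Big(\int f\,d\mu\Big)^2-\|\phi'\|^2\geq2\Big(\int f\,d\mu\Big)^2-\int f^2d\mu>0.
\]
Expand $f$ in characters. By the mean ergodic theorem, $\langle\Pi R(n)\pi(\xi)\Omega,\pi(\eta)\Omega\rangle$ is the Ces\`aro mean of $\mathsf a(n+s)$.
\end{proof}

\begin{lemma}[Torsion Lemma]\label{tors}
There is an integer $m\geq1$ with the following property. Let $n_1,n_2,\ldots\in G$ have a common adapted pair, and put $\mathsf a_*(s)=\lim_i\mathsf a(n_i+s)$, the limit being along an ultrafilter. If $z\in\X$ satisfies $\gamma(A^sz)=1$ whenever $\mathsf a_*(s)\ne0$, then $mz=0$.
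\end{lemma}

\begin{proof}
Let $Q$ be the weak limit of $R(n_i)$. The mean of $\mathsf a_*$ is $\langle\Pi Q\pi(\xi)\Omega,\pi(\eta)\Omega\rangle$, which has modulus at least $c$. Since $|\mathsf a_*|\le1$, this function is nonzero at two points $s$ and $s+d$ with $1\le d\le2/c$.

The functional $a\mapsto\omega(\eta,a\xi)$ on the field $K$ is nonzero, and $A^d\notin\Q$. Hence the characters $\gamma$ and $\gamma\circ A^d$ are independent, and their common kernel is finite. It contains $A^sz$. Only finitely many such kernels occur, and we let $m$ annihilate them all.
\end{proof}

We fix this $m$, and put $y(n)=m\,x(n)$.

\begin{lemma}[Transition Lemma]\label{trans}
If $y(n+s)\to0$ as $s\to-\infty$, then $y(n+s)\to0$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
The point $y(n)$ lies on the unstable line of $0$. So $x(n)=\tau+z$, where $m\tau=0$ and $A^sz\to0$ as $s\to-\infty$. Take a pair adapted to $n$. By \eqref{comm},
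\[
\kappa(s):=\mathsf b(n+s)-\gamma(A^s\tau)\mathsf a(n+s)=\big(\gamma(A^sz)-1\big)\gamma(A^s\tau)\mathsf a(n+s).
\]
The sequence $\gamma(A^s\tau)$ is periodic. Hence the first expression shows that $\kappa$ is the sequence of Fourier coefficients of a complex measure on the circle. The second shows that $\kappa(s)\to0$ as $s\to-\infty$. Rajchman's theorem (see \cite{dLK}) says that such a sequence then tends to $0$ as $s\to+\infty$ as well.

Let $z'=\lim A^{s_i}z$, with $s_i\to+\infty$. Lemma \ref{tors}, applied to $n_i=n+s_i$, gives $mz'=0$. Thus $y(n+s)=mA^sz\to0$.
\end{proof}

\subsection{Completion of the proof}
\textbf{Proof of Theorem \ref{A}(2).} If $w(\mu)\geq\frac12$, write $\mu=\frac12(\Leb+\nu)$. Then $(\mu,\mu)$ is the average of $(\Leb,\nu)$ and $(\nu,\Leb)$, so it is dual.

Suppose that $w(\mu)<\frac12$, and let $t=\lim\lambda^T/N\ne0$. Then $x(T)$ is the image of $(t,0)$, so its backward orbit tends to $0$. By Lemma \ref{trans}, $y(T)$ lies on the stable line of $0$. This means that $mt=a^+$ for some $a\in\OO$. Hence we can write $t_*/t=b^+/k$ with $b\in\OO$ and $k\geq1$.

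Lemma \ref{ehr} gives a $\sigma_t$-state $\varphi$ for the pair $(\mu,\mu)$. The function $(\xi,k\eta)\mapsto\varphi(\xi,b\eta)$ is a $\sigma_{t_*}$-state on $\Lambda\times k\Lambda$. Extending it by zero shows that $(\mu,k^*\bar b_*\mu)$ is dual. \qed

\medskip\noindent
\textbf{Proof of Theorem \ref{A}(3).} The diagonal action of $A$ preserves $\sigma_{t_*}$. By averaging, we may realize a dual pair by an $A$-invariant state. Since $t_*=(2\delta)^+$ with $2\delta\in\OO$, we have
\[
t_*\xi^-(A^s\eta)^+=\omega(2\delta A^s\eta,\xi)+O(|\lambda|^{-s})\qquad(s\geq0),
\]
and the first term on the right is an integer. It follows that $\sigma_{t_*}(v,A^sv')\to0$ modulo $\Z$ as $|s|\to\infty$. So the action on $C^*(\Lambda^2,\sigma_{t_*})$ is asymptotically abelian in norm.

For such an action every extremal invariant state is clustering in the mean: the Ces\`aro mean of $\varphi(F\cdot A^sF')$ is $\varphi(F)\varphi(F')$ \cite[\S4.3]{BR}. Both marginals of such a state are therefore ergodic. Choquet's theorem finishes the proof. \qed

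\medskip\noindent
\textbf{Proof of Corollary \ref{B}.} Let $z_\eta$ be the image of $t_*\eta^+v_+$ in $\T$. It is homoclinic, and it is nonzero for $\eta\neq0$. In a Weyl system for $\sigma_{t_*}$, the operators $W(\xi,0)$ generate a representation of $C(\T)$. Conjugation by $W(0,\eta)$ translates this representation by $\pm z_\eta$.

(1) Suppose that $(\alpha,\beta)$ is dual and $\alpha$ is rigid. For $\eta\ne0$, the vectors $\psi$ and $W(0,\eta)\psi$ have mutually singular spectral measures. So they are orthogonal, and $\beta=\Leb$. Now decompose the pair $(\mu,\mu')$ of Theorem \ref{A}(2) into ergodic pairs. The rigid components of $\mu$ are all matched with $\Leb$, so they weigh at most $w(\mu')=w(\mu)$.

(2) Let $\rho$ be a convex combination, with positive coefficients, of all the homoclinic translates of $\alpha$. These translations act on $L^2(\rho)$ by unitary operators $V_z$. Put $\psi=(d\alpha/d\rho)^{1/2}$. Then $\langle V_z\psi,\psi\rangle$ is the Hellinger affinity of $\alpha$ and its translate by $z$. As a function on the homoclinic group it is positive definite and $A$-invariant. So it is the Fourier transform of an invariant measure $\beta_1$, and $\beta_1\ne\Leb$ because $\alpha$ is not rigid.

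The operators $V_{z_\eta}$ and the multiplications by $e_\xi$ generate a Weyl system for $\sigma_{\pm t_*}$. Its state at $\psi$ shows that $(\alpha,(2\bar\delta)_*\beta_1)$ is dual, and the second measure is not $\Leb$. By Theorem \ref{A}(3), $(\alpha,\beta)$ is dual for some ergodic $\beta\neq\Leb$. Apply Theorem \ref{A}(1). \qed

\section{Proof of the Zero--Half Law}\label{s5}
Clearly (b) implies (a). In the next two subsections we assume (a) and prove (c), keeping the notation of Section \ref{ultra}.

\subsection{Bad times}
Let $\mathcal N\subset\X$ be the image of a small closed box around $0$ in $K_\R$. If the box is small enough, a backward orbit contained in $\mathcal N$ tends to $0$, and the only full orbit contained in $\mathcal N$ is $\{0\}$.

Call $n\in G$ \emph{bad} if $mA^n/N\notin\mathcal N$ for almost all $j$, and \emph{good} otherwise. Then $y$ vanishes on every coset without bad times. Call a bad time $n$ \emph{leading} if $n-s$ is good for all $s\geq1$. By Lemma \ref{trans}, the coset of a leading time contains only finitely many bad times.

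\begin{lemma}[One-sided Lemma]\label{key}
There is no sequence $n_1,n_2,\ldots$ of leading times with the following property. For every $k\geq1$, the function $y$ vanishes on the coset of
\begin{equation}\label{alt}
n_{i_0}+(n_{i_1}-n_{i_2})+\dots+(n_{i_{2k-1}}-n_{i_{2k}}),
\end{equation}
provided that each of $i_0,i_1,\ldots,i_{2k}$ is large enough in terms of $k$ and the preceding indices.
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that the $n_i$ have a common adapted pair. Consider
\[
\kappa=\mathsf b^m-\mathsf a^m=(\gamma(y)-1)\,\mathsf a^m .
\]
The first expression shows that $\kappa(n)=\langle S(n)\phi,\phi'\rangle$ for a unitary representation $S$ of $G$. Let $Q$ be the weak limit of $S(n_i)$ along an ultrafilter. It lies in the commutative von Neumann algebra generated by $S(G)$.

The number $\langle S(s)Q(QQ^*)^k\phi,\phi'\rangle$ is an iterated limit of values of $\kappa$ on the cosets of \eqref{alt}. So it vanishes for all $k\geq1$. The range projection of $Q$ is a strong limit of polynomials in $QQ^*$ without constant term. Hence $\langle S(s)Q\phi,\phi'\rangle=0$. With $z=\lim y(n_i)$, this says that
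\[
\big(\gamma(A^sz)-1\big)\,\mathsf a_*(s)^m=0\qquad\text{for all }s.
\]
By Lemma \ref{tors}, $z$ is a torsion point, and so it is periodic. Its backward orbit $A^{-s}z$, $s\geq1$, lies in $\mathcal N$ and therefore tends to $0$. Thus $z=0$. But $z$ is not in the interior of $\mathcal N$, since the $n_i$ are bad.
\end{proof}

\begin{lemma}[Counting Lemma]\label{count}\
\begin{enumerate}
\item For each $C$, the interval $[0,CT]$ contains finitely many bad times.
\item There is an integer $k_0$ such that, if $n,l\in G$, $l\geq1$, and all times in $[n-k_0l,n)$ are good, then $[n,n+l]$ contains at most $k_0$ bad times.
\end{enumerate}
\end{lemma}

\begin{proof}
If either assertion fails, there are consecutive bad times $t_1<t_2<\cdots$ and an infinite $g\in G$ with two properties:
\begin{itemize}
\item all times in $[t_1-g,t_1)$ are good;
\item for every $k$, we have $k(t_{i'}-t_i)\le g$ for all large $i<i'$.
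\end{itemize}
In case (1), take the first positive bad times and $g=t_1\geq T/2$. The real numbers $\lim t_i/T$ are nondecreasing and bounded, so they converge. In case (2), choose a counterexample for every $k_0$. At the index $j$, use the counterexample number $k_0(j)$, where $k_0(j)\to\infty$ slowly.

The first $t_i$ in any coset is leading. So the $t_i$ meet infinitely many cosets, and we let $n_1<n_2<\cdots$ be their leading times. For large increasing indices, the coset of \eqref{alt} lies in $[t_1-g,n_{i_0})$. This interval contains finitely many bad times. As $i_{2k}$ varies, the cosets of \eqref{alt} are distinct, so they eventually avoid these bad times. This contradicts Lemma \ref{key}.
\end{proof}

\subsection{The expansion of $1/N$}
Let $G_1$ be the group of $n\in G$ with $n=O(T)$. The \emph{level} of $n\in G_1$ is the real number $[n]=\lim n/T$. Let $G_0$ be the subgroup of level $0$.

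We identify $K$ with $\Q(\lambda)$ and work in its ultrapower. Let $\F$ be the subfield generated by $K$ and the $\lambda^g$, $g\in G_0$. A nonzero element of $\F$ has height $N^{o(1)}$, so it and its conjugate have absolute value $N^{o(1)}$. It follows that asymptotic expansions $\sum c_i\lambda^{-g_i}$, with $c_i\in\F$ and $[g_i]$ increasing to infinity, are unique, level by level.

\step1 \emph{Digits.} For $n\geq0$ choose $z_n\in K$, congruent to $mA^n/N$ modulo $\OO$, in a fixed bounded set. Choose it in the small box when $n$ is good, so that $z_0=m/N$. The digits $d_n=Az_{n-1}-z_n$ lie in a fixed finite subset of $\OO$. They vanish unless $n$ or $n-1$ is bad. By iteration,
\[
\frac mN=\sum_{1\le l\le n}d_l\lambda^{-l}+O(|\lambda|^{-n}).
\]
Let $D(h)$ be the sum of the terms $d_l\lambda^{-l}$ with $[l]=h$. By Lemma \ref{count}, only finitely many levels below any bound occur, and each $D(h)$ has at most $2k_0$ terms. Thus $\sum_hD(h)$ is the asymptotic expansion of $m/N$.

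If $D(h)\ne0$, there is a bad time on level $h$. If $h\geq0$ and $D(h)=0$, then $y$ vanishes on the levels $\pm h$. Indeed, for $[n]=h$, the element $\lambda^n(m/N-\sum_{h'<h}D(h'))$ represents $mA^n/N$ modulo $\OO$, and both it and its conjugate tend to $0$. For negative levels use $y(-n)=\overline{y(n)}$.

\step2 \emph{The expansion of $N$ is finite.} Invert the expansion of $m/N$. We obtain
\[
N/m=S+c_0+O(N^{-\epsilon})
\]
for some $\epsilon>0$. Here $c_0\in\F$, and $S$ is a finite sum of terms $c\lambda^g$ with $c\in\F$ and $[g]>0$. The conjugate $\bar S$ is $O(N^{-\epsilon})$, after decreasing $\epsilon$.

The rational number $N/m-S-\bar S$ has denominator $N^{o(1)}$, and it differs from $c_0$ by $O(N^{-\epsilon})$. The difference has height $N^{o(1)}$, so it is zero. Thus $N/m=S+c_0+\bar S$.

The levels in this sum generate a free abelian group $H$ of finite rank, which we lift to a subgroup of $G_1$. We get
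\begin{equation}\label{fin}
\frac Nm=\sum_{h\in\Sigma}c_h\lambda^h,\qquad c_h\in\F^\times,
\end{equation}
where $\Sigma=-\Sigma$ is a finite subset of $H$. Its largest element $v$ has level $1$.

\step3 \emph{The group $H$ has rank one.} Let $\mathcal C\subset H\otimes\R$ be the pointed cone generated by $v-\Sigma$. Inverting \eqref{fin} by a geometric series shows that $D$ is supported in $v+\mathcal C$.

Suppose that $H$ has rank at least two. Choose an extreme ray of $\mathcal C$, generated by a primitive $u\in H$. Choose a linear form $\ell\geq0$ on $\mathcal C$ which vanishes exactly on this ray. Some $h\in\Sigma$ has $\ell(v-h)>0$. Also $\ell(v+h)\geq0$, so $\ell(v)>0$.

Along the ray, the terms $D(v+ku)$ come from the reciprocal of a nonconstant polynomial in one variable. So they are nonzero for a sequence $k_1<k_2<\cdots$. Let $n_i$ be the first bad time on the level of $v+k_iu$.

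When $i_{2k}$ is large, \eqref{alt} lies on the level of $v-k'u$ for some $k'>0$. This point is not in $v+\mathcal C$. It is not in $-(v+\mathcal C)$ either, because $\ell$ is positive at it. By Step 1, $y$ vanishes on that level. This contradicts Lemma \ref{key}.

\step4 \emph{Summation.} Write $H=\Z M$ with $[M]>0$, and put $D_k=\lambda^{kM}D(kM)$. Let $\mathcal R$ be the ring of finite sums of terms $\pm\lambda^g$ with $g\in G_0$. Choose an integer $f\geq1$ with $f\OO\subset\Z[\lambda]$. Each $fD_k$ is then a sum of boundedly many such terms. By \eqref{fin}, for large $k$ this sequence satisfies a linear recurrence over $\F$. The following lemma is proved in the Appendix.

\begin{lemma}\label{rec}
Suppose that $\sum_{s=0}^\nu p_sE_{k+s}=0$ for large $k$, where $p_s\in\mathcal R$ and $p_0p_\nu\ne0$. Suppose that each $E_k$ is a sum of boundedly many terms $\pm\lambda^g$, $g\in G_0$. Then for large $k$ we have a finite decomposition $E_k=\sum_iE^{(i)}_k$, with
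\[
E_k^{(i)}\in\mathcal R,\qquad E^{(i)}_{k+q_i}=\lambda^{g_i}E^{(i)}_k,\qquad q_i\geq1,\quad g_i\in G_0 .
\]
\end{lemma}

Apply the lemma to $E_k=fD_k$ and sum the geometric series. We find that $fm/N$ has the same asymptotic expansion as a finite sum of terms $\pm\lambda^a$ and $\pm\lambda^a/(\lambda^{P_i}-1)$. Here $a\in G_1$, and $P_i=q_iM-g_i$ has positive level. Both quantities have height $N^{O(1)}$, so they are equal. Finally, $\lambda^a=(\lambda^{a+1}-\lambda^a)/(\lambda-1)$. Hence an identity \eqref{comb}, with one value of $k$, holds for almost all $j$. This proves (c). \qed

\subsection{Eigenvectors with small Lebesgue weight}
We now assume (c) and prove (b). Pass to a subsequence on which $m$ and $r$ are constant, and each $P_i$ is constant or tends to infinity. Multiplying \eqref{comb} by a fixed integer moves the terms with constant $P_i$ into $\OO$. After changing $m$ and $r$, we have
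\[
\frac mN\equiv\sum_{i=1}^r\pm\frac{A^{a_i}}{A^{P_i}-1}\pmod\OO,\qquad P_i\to\infty .
\]
We may take $|a_i|\le P_i/2$, and assume that $a_i$ is constant or $|a_i|\to\infty$.

Modulo $\OO$, the element $A^n/(A^P-1)$ depends only on $n$ modulo $P$. It has a representative of norm $O(|\lambda|^{-\dist(n,P\Z)})$. Put $\xi_0=(2m,0)$. Then $\omega(A^n\xi_0,\xi_0)/N$ is congruent modulo $4\Z$ to a sum of $r$ periodic functions with corresponding bounds. Since it is odd in $n$, we may take odd parts and obtain
\begin{equation}\label{theta}
\frac{\omega(A^n\xi_0,\xi_0)}N\equiv\sum_{i=1}^r\theta_i(n)\pmod{2\Z},\qquad
|\theta_i(n)|\le C|\lambda|^{-\dist(n,\{\pm a_i\})}.
\end{equation}
Here $\theta_i$ is an odd real function on $\Z/P_i$, and the distance is taken in $\Z/P_i$. Fix a small $\epsilon>0$. Implied constants below do not depend on it.

\step1 \emph{A set of almost commuting times.} Choose $b$ with $4C\sum_{d\geq b}|\lambda|^{-d}\le\epsilon$. Choose pairwise coprime integers $B_i>12b$, with $B_i>|a_i|+b$ when $a_i$ is constant. Put $B=\prod B_i$, and choose integers $J\geq B/\epsilon^2$ and $L\geq JB/\epsilon$.

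Cut $[0,P_i)$ into intervals of length $L$, discarding the remainder. We choose one residue class modulo $B_i$ in each interval, so that their union $S_i\subset\Z/P_i$ satisfies
\[
\dist(n-n',\{\pm a_i\})\geq b\qquad\text{for distinct }n,n'\in S_i .
\]
Within one interval this is automatic for large $j$. For each sign, an interval interacts with at most three others, and each of these forbids at most $2b$ classes. So the classes can be chosen one after another. As $\theta_i(0)=0$, we get
\begin{equation}\label{schur}
\sum_{n'\in S_i}|\theta_i(n-n')|\le\epsilon\qquad(n\in S_i).
\end{equation}

Let $P$ be a common multiple of the $P_i$ and of the order of $A$ modulo $2N$. Let $S$ be the set of $n\in[0,P)$ which reduce into every $S_i$. By the Chinese remainder theorem, for all but a proportion $O(\epsilon)$ of the $n\in[0,P)$,
\begin{equation}\label{prog}
S\cap[n,n+JB)=\{n+s+lB:0\le l<J\}\quad\text{for some }s=s(n)\in[0,B).
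\end{equation}

\step2 \emph{A Gaussian state.} For $v\in\Z^S$ put $p(v)=\sum v_nA^n\xi_0$. Let $v^{(i)}$ be the push-forward of $v$ to $S_i$, and put $\|v\|^2=|v|^2+\sum_i|v^{(i)}|^2$, using $\ell^2$ norms on the right. By \eqref{theta}, \eqref{schur} and Schur's test, the pull-back of $\omega/N$ by $p$ is congruent modulo $2\Z$ to a form bounded by $\epsilon\|v\|\|v'\|$. So $g(v)=\exp(-2\epsilon\|v\|^2)$ is a state for this pull-back.

The operator
\[
\varrho=\sum_vg(v)\,\pi(p(v))^*
\]
is positive semidefinite. Indeed, for any vector $\psi$, the function $g(v)\overline{\langle\pi(p(v))\psi,\psi\rangle}$ is positive definite by (S2). It is summable, so its sum is nonnegative.

Let $\Gamma=p^{-1}(N\Lambda)$. All the $p(v)$ lie in $2\Lambda$. Hence, by \eqref{std}, the normalized trace of $\pi(p(v))^*\pi(p(v'))$ is $1$ if $v-v'\in\Gamma$, and $0$ otherwise. Let $\mathbf e_n$ be the basis vector at $n\in S$. Then
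\begin{equation}\label{bias}
\frac{\Tr(\varrho\,\pi(A^n\xi_0))}{\Tr\varrho}
=\frac{\sum_{v\in\Gamma}g(\mathbf e_n+v)}{\sum_{v\in\Gamma}g(v)}
\geq g(\mathbf e_n)=e^{-2(r+1)\epsilon}.
\end{equation}
The inequality is a standard one for Gaussian sums over lattices: pair $v$ with $-v$, and use $\cosh\geq1$.

\step3 \emph{The Lebesgue weight.} Put
\[
F_s=\frac1J\sum_{0\le l<J}\operatorname{Re}e_{A^{s+lB}\xi_0},\qquad F=\max_{0\le s<B}F_s .
\]
Then $|F|\le1$. By orthogonality, $\int|F|\,d\Leb\le(B/J)^{1/2}\le\epsilon$.

Average the density matrices $U^{-n}\varrho U^n/\Tr\varrho$ over $n\in[0,P)$. Split this average according to the value of $s(n)$, with one more part for the $n$ at which \eqref{prog} fails. Along a subsequence each part has a positive measure as its semiclassical limit. By \eqref{prog} and \eqref{bias}, the mean of $F_s$ on the part $s(n)=s$ is $1-O(\epsilon)$. So the total limit $\nu$ satisfies $\int F\,d\nu\geq1-O(\epsilon)$.

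The averaged density matrix commutes with $U$, so it is a mixture of eigenvectors. Approximate $F$ uniformly within $\epsilon$ by a real trigonometric polynomial, and choose eigenvectors which maximize its expectation. They give a semiclassical measure $\mu$ with
\[
1-O(\epsilon)\le\int F\,d\mu\le\epsilon+1-w(\mu).
\]
Hence $w(\mu)=O(\epsilon)$. This proves (b), and with it Theorem \ref{C}. \qed

\appendix
\section{Proofs of the Technical Lemmas}

\subsection{Proof of Lemma \ref{schr}}
On $L^2(\R)$, let $W(\xi,0)$ be multiplication by $e_\xi(qv_+)=e(-\xi^-q)$. Let $W(0,\eta)\psi(q)=\psi(q-t\eta^+)$. The transform $\mathcal F_t$ turns the latter operator into multiplication by $e(\eta^+p)=e_\eta(pv_-)$. These operators generate a Weyl system for $\sigma_t$. So (1) implies (2), by compactness of the set of states.

The points $(\xi^-,\eta^+)$ are dense in $\R^2$, and they determine $(\xi,\eta)$. Hence this Weyl system is irreducible, and no nonzero $v$ satisfies $\sigma_t(v,\Lambda^2)\subset\Z$. The second property implies that $C^*(\Lambda^2,\sigma_t)$ is simple \cite{Sl}. Our representation is therefore faithful. As the algebra is also unital, its image contains no nonzero compact operator. By Glimm's lemma \cite[11.2.1]{Di}, every state is then a weak limit of vector states of this representation. So (2) implies (1). \qed

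\subsection{Proof of Lemma \ref{rec}}
We may assume that $\nu\geq1$. Any $\nu$ consecutive values determine a solution $(E_k)_{k\in\Z}$ of the recurrence in $\F$. Call a solution \emph{elementary} if it has values in $\mathcal R$ and $E_{k+q}=\lambda^gE_k$ for some $q\geq1$ and $g\in G_0$.

We write elements of $\mathcal R$ with the least possible number of terms $\pm\lambda^g$. The \emph{window} at $k$ is $(E_k,\ldots,E_{k+\nu-1})$, and its \emph{length} is its total number of terms. We prove the following by induction on $n$.

\medskip\noindent
\emph{There is $L(n)$ such that a solution whose windows at $k=0,\ldots,L(n)$ lie in $\mathcal R^\nu$ and have length at most $n$ is a finite sum of elementary solutions.}

\medskip\noindent
The case $n=0$ is trivial, and the lemma follows from this statement.

\step1 \emph{Splitting.} A nonzero sum of at most $n'$ terms, with least exponent $g$, has absolute value at least $|\lambda|^g/n'$. Indeed, after division by $\lambda^g$ it is an algebraic integer whose conjugate has absolute value at most $n'$. Consequently, a vanishing sum of $n'$ terms splits into vanishing sums at every gap between exponents which exceeds $2\log n'/\log|\lambda|$.

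Give $G_0$ the word metric defined by $1$ and the exponents of the $p_s$, allowing the value $\infty$. Its balls are finite. By the above, there is $\Delta=\Delta(n)$ with the following property. If the terms of $E_k,\ldots,E_{k+\nu}$ are divided into two classes whose exponents are at distance greater than $\Delta$, then each class satisfies the recurrence at $k$ by itself.

A nonempty class cannot consist of terms of $E_{k+\nu}$ alone. Their sum would vanish, against minimality. Hence every exponent of $E_{k+\nu}$ is within $\Delta'=2n\Delta$ of an exponent in the window at $k$.

\step2 \emph{Induction.} Put $L'=L(n-1)$. Suppose first that, for some $k\le L(n)-L'$, the terms of the window at $k$ fall into two nonempty classes at distance greater than $2L'\Delta'+\Delta$. By Step 1, the classes remain separated for the next $L'$ steps, and each of them defines a solution. Both solutions are nonzero by minimality, so all their windows are nonzero. Each therefore has windows of length at most $n-1$ during these steps, and the induction hypothesis applies to both.

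Otherwise, the exponents in each window with $k\le L(n)-L'$ form a set of diameter bounded in terms of $n$. Up to multiplication by some $\lambda^g$, only finitely many such windows exist. If $L(n)$ is large enough, two of our windows differ by such a factor. Then the solution is elementary. \qed

\begin{thebibliography}{BoD2}
\bibitem[Be]{Be} J.-P. B\'ezivin, Sur un th\'eor\`eme de G. P\'olya. \emph{J. Reine Angew. Math.} 364 (1986).
\bibitem[BNS]{BNS} F. Benatti, H. Narnhofer and G. L. Sewell, A non-commutative version of the Arnold cat map. \emph{Lett. Math. Phys.} 21 (1991).
\bibitem[BoD1]{BoD1} F. Bonechi and S. De Bi\`evre, Exponential mixing and $|\ln\hbar|$ time scales in quantized hyperbolic maps on the torus. \emph{Comm. Math. Phys.} 211 (2000).
\bibitem[BoD2]{BoD2} F. Bonechi and S. De Bi\`evre, Controlling strong scarring for quantized ergodic toral automorphisms. \emph{Duke Math. J.} 117 (2003).
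\bibitem[Bou]{Bou} J. Bourgain, A remark on quantum ergodicity for CAT maps. \emph{Lecture Notes in Math.} 1910 (2007).
\bibitem[BD]{BD} A. Bouzouina and S. De Bi\`evre, Equipartition of the eigenfunctions of quantized ergodic maps on the torus. \emph{Comm. Math. Phys.} 178 (1996).
\bibitem[Bow]{Bow} R. Bowen, Periodic points and measures for Axiom A diffeomorphisms. \emph{Trans. Amer. Math. Soc.} 154 (1971).
\bibitem[BR]{BR} O. Bratteli and D. W. Robinson, \emph{Operator Algebras and Quantum Statistical Mechanics 1}. Second edition, Springer, 1987.
\bibitem[Br]{Br} S. Brooks, On the entropy of quantum limits for 2-dimensional cat maps. \emph{Comm. Math. Phys.} 293 (2010).
\bibitem[Co]{Co} P. J. Cohen, On a conjecture of Littlewood and idempotent measures. \emph{Amer. J. Math.} 82 (1960).
\bibitem[dLK]{dLK} K. de Leeuw and Y. Katznelson, The two sides of a Fourier--Stieltjes transform and almost idempotent measures. \emph{Israel J. Math.} 8 (1970).
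\bibitem[Di]{Di} J. Dixmier, \emph{$C^*$-Algebras}. North-Holland, 1977.
\bibitem[FN]{FN} F. Faure and S. Nonnenmacher, On the maximal scarring for quantum cat map eigenstates. \emph{Comm. Math. Phys.} 245 (2004).
\bibitem[FND]{FND} F. Faure, S. Nonnenmacher and S. De Bi\`evre, Scarred eigenstates for quantum cat maps of minimal periods. \emph{Comm. Math. Phys.} 239 (2003).
\bibitem[FD]{FD} V. Ferrari-Dominguez, Semiclassical measures for quantized elliptic and parabolic symplectic linear maps of the multidimensional torus. arXiv:2610.26382.
\bibitem[GH]{GH} S. Gurevich and R. Hadani, Proof of the Kurlberg--Rudnick rate conjecture. \emph{Ann. of Math.} 174 (2011).
\bibitem[HR]{HR} U. Haagerup and M. R\o rdam, Perturbations of the rotation $C^*$-algebras and of the Heisenberg commutation relation. \emph{Duke Math. J.} 77 (1995).
\bibitem[HB]{HB} J. H. Hannay and M. V. Berry, Quantization of linear maps on a torus -- Fresnel diffraction by a periodic grating. \emph{Physica D} 1 (1980).
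\bibitem[He]{He} H. Helson, On a theorem of Szeg\"o. \emph{Proc. Amer. Math. Soc.} 6 (1955).
\bibitem[IA]{IA} T. It\^o and I. Amemiya, A simple proof of the theorem of P. J. Cohen. \emph{Bull. Amer. Math. Soc.} 70 (1964).
\bibitem[KR1]{KR1} P. Kurlberg and Z. Rudnick, Hecke theory and equidistribution for the quantization of linear maps of the torus. \emph{Duke Math. J.} 103 (2000).
\bibitem[KR2]{KR2} P. Kurlberg and Z. Rudnick, On quantum ergodicity for linear maps of the torus. \emph{Comm. Math. Phys.} 222 (2001).
\bibitem[NT]{NT} H. Narnhofer and W. Thirring, $C^*$-dynamical systems that are asymptotically highly anticommutative. \emph{Lett. Math. Phys.} 35 (1995).
\bibitem[No]{No} S. Nonnenmacher, Quantum ergodicity and semiclassical measures: mathematical results. arXiv:2606.12098.
\bibitem[Ri]{Ri} G. Rivi\`ere, Entropy of quantum limits for symplectic linear maps of the multidimensional torus. arXiv:1003.5061.
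\bibitem[Sc]{Sc} N. Schwartz, The full delocalization of eigenstates for the quantized cat map. \emph{Pure Appl. Anal.} 6 (2024).
\bibitem[Sl]{Sl} J. Slawny, On factor representations and the $C^*$-algebra of canonical commutation relations. \emph{Comm. Math. Phys.} 24 (1972).
\end{thebibliography}

\end{document}
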